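\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\title{Very ample line bundles of arbitrary type\\ on generic Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to finitely many types in all dimensions together, when a generic polarized abelian variety is embedded by its complete linear system. In large dimension $g$ this happens exactly when there are more than $g$ odd theta functions and the type is not $(1,\dots,1,2,\dots,2,4)$. In large dimension we also show that secant loci have the expected dimension away from symmetric configurations, and we find the exact threshold for $k$-very ampleness, $k\ge4$, for a class of types which includes $(1,\dots,1,d)$.
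\end{abstract}

Mathematics Classification Number: 14C20, 14K10, 14K25.

\section{Introduction}

Let $(A,L)$ be a complex polarized abelian variety of dimension $g$ and type $\delta=(d_1,\dots,d_g)$, and let $\phi_L$ be the rational map given by $|L|$. We ask for which $\delta$ the map $\phi_L$ is an embedding when $(A,L)$ is generic. Write $t$ for the number of even $d_i$, and put
$$h=h^0(L)=d_1\cdots d_g,\qquad h^-=(h-2^t)/2 .$$
Thus $h^-$ is the number of independent odd theta functions of type $\delta$ and characteristic zero.

For $d_1\ge2$ the question is answered by the theorems of Lefschetz and Ohbuchi (see [3], [11]), and for $g=2$ by Ramanan [12]. In higher dimension Debarre, Hulek and Spandaw proved the following.

\begin{thm}
{\rm (See [5].)} For a generic pair $(A,L)$ of type $(1,\dots,1,d)$, the map $\phi_L$ is a morphism if $d>g$, is birational onto its image if $d>g+1$, and is an embedding if $d>2^g$.
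\end{thm}

They conjectured ([5], Conjecture 4) that for $d>g>2$ the ramification of $\phi_L$ has dimension $2g-d$, and that $\phi_L$ is an embedding outside a closed set of dimension $2g+1-d$. Iyer [8] used the odd theta functions to show that this fails for $d=2g+2$. Among the other types, Nagaraj and Ramanan [10] studied $(1,2,\dots,2)$. Iyer [7] proved birationality for the types $(1,\dots,1,2,\dots,2,4,\dots,4)$ with $h=2^g$, and found that $(1,2,4)$ does not give an embedding. For arbitrary $\delta$, Ito [6] showed that a generic pair is projectively normal, hence embedded, when $h>2^{2g-1}$.

Our main result is

\begin{thm}\label{main}
There is an integer $g_0$ such that, for $g\ge g_0$ and every type $\delta$, the line bundle $L$ of a generic pair $(A,L)$ is very ample if and only if

a) $h^-\ge g+1$, and

b) $\delta$ is not of the form $(1,\dots,1,2,\dots,2,4)$ with $d_1=1$.
\end{thm}

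By Ito's bound, this criterion is therefore correct for all but finitely many pairs $(g,\delta)$. We do not determine these exceptions, and the $g_0$ given by our proof is very large. Exceptions do occur: see Section 6. The proof also decides the conjecture above.

\begin{cor}\label{dhs}
For large $g$, Conjecture 4 of {\rm [5]} holds for every $d>g$ other than $d=2g+2$.
\end{cor}

Recall that $L$ is $k$-very ample if every subscheme of length $k+1$ imposes independent conditions on $H^0(L)$. For abelian surfaces this was studied in [2]. A count of parameters for $k+1$ distinct points suggests a threshold near $h=(k+1)g$. For $k\ge4$ the true threshold is near $2(k-1)g$. It is caused by non-curvilinear schemes supported at a point of order two.

\begin{thm}\label{higher}
Let $k\ge4$ and let $g$ be large in terms of $k$. Suppose $h\ge 8(k+1)^3\,2^t$. Then the line bundle of a generic pair of type $\delta$ is $k$-very ample if and only if
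$$h^->(k-1)g-\binom{k-1}{2}.$$
For the type $(1,\dots,1,d)$, with $d$ arbitrary, the condition is $d\ge 2(k-1)g-(k-1)(k-2)+3$.
\end{thm}

Away from the symmetries of $(A,L)$, theta functions behave like general sections. Let $K(L)=\{a\in A: t_a^*L\simeq L\}$.

\begin{thm}\label{secant}
Let $r\ge1$, let $g$ be large in terms of $r$, and let $(A,L)$ be generic of any type. Consider the scheme of tuples $(x_1,\dots,x_r)$ with $2x_i\notin K(L)$ and $x_i\pm x_j\notin K(L)$ for $i\ne j$, together with a linear relation between the evaluations of $H^0(L)$ at the $x_i$, taken up to a scalar and having no zero coefficient. This scheme is empty or smooth of dimension $r(g+1)-h-1$.
\end{thm}

The starting point is the use of the heat equation by Andreotti and Mayer [1]. If an unexpected linear relation persists over the moduli space, then some sum of translates of theta functions has a triple zero. We show in Section 3 that such a sum has to be an odd function, so that the relation is explained by a symmetry. As in [5], we degenerate. However, the toric rank is kept bounded, and we do not try to embed the limit. We use instead that theta functions on the large abelian part have small singular loci, which is proved in Section 2. The theorems are deduced in Sections 4 and 5.

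\medskip
\noindent{\bf Notation:} Put $\e(x)=\exp(2\pi ix)$ and let $\HH_g$ be the Siegel upper half space. ``Almost all'' refers to Lebesgue measure.

A {\it function of level} $N$ is a function $f:\Q^g\to\C$ supported on $\frac1N\Z^g$ and invariant under $N\Z^g$. Let $W$ be a vector space of such functions. The {\it length} of a map $\varphi:\frac1N\Z^g\to W$ is the dimension of the span of its translates. If it is finite, then $\varphi(\nu)=\sum_z\e(\nu\cdot z)P_z(\nu)$ with non-zero $W$-valued polynomials $P_z$. The $z\in\C^g/N\Z^g$ which occur are the {\it exponents} of $\varphi$. For $\tau\in\HH_g$ put
$$\Theta_\varphi(w)=\sum_\nu\varphi(\nu)(\nu)\,\e(\tfrac12\nu\cdot\tau\nu+\nu\cdot w).$$
If $\varphi$ is the constant $f$, we write $\theta_f$. If $\varphi(\nu)=\e(\nu\cdot x)P(2\pi i\nu)f$, then $\Theta_\varphi(w)=(P(\partial)\theta_f)(x+w)$. The {\it heat equation} says that the derivatives of $\Theta_\varphi$ in the entries of $\tau$ are non-zero constant multiples of its second derivatives in $w$.

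\section{Singular loci of theta functions}

In this section $W$ is a space of functions of level $N$ on $\Q^n$, with $\dim W\le Cn$ for a positive integer $C$. For $\tau\in\HH_n$ put $\Pi=N(\Z^n+\tau\Z^n)$ and $B=\C^n/\Pi$. For $\omega=a+\tau c\in\Pi$,
\begin{equation}\label{auto}
\Theta_\varphi(w+\omega)=\e(-\tfrac12c\cdot\tau c-c\cdot w)\,\Theta_{\varphi(\cdot-c)}(w).
\end{equation}
In particular the $\theta_f$ are sections of an ample line bundle $\cL$ on $B$.

For almost all $\tau$ the variety $B$ is simple, and we assume this. If $\Gamma$ is the normalization of a curve in $B$, then $H^1(B,\Q)\to H^1(\Gamma,\Q)$ is injective. So no non-zero constant $1$-form vanishes on $\Gamma$, and $\mathrm{Pic}^0B\to\mathrm{Pic}^0\Gamma$ has finite kernel.

The next proof begins with the tangent cone argument of [1] and [4].

\begin{lemma}\label{sing}
For almost all $\tau$, and all non-zero $f\in W$, the set $\{\theta_f=0,\ \nabla\theta_f=0\}$ has codimension greater than $n/(4C+2)$.
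\end{lemma}

\pf For each $\mu\ge2$, consider the triples $(\tau,[f],w)$ such that $\theta_f$ has multiplicity $\mu$ at $w$. Partition them into countably many complex manifolds on which the projections to $\HH_n\times\PP W$ and to $\HH_n$ have constant rank. For almost all $\tau$, every stratum meeting the fibre over $\tau$ submerses to $\HH_n$.

Suppose the assertion fails for such a $\tau$ and some $f$. Then some stratum has a fibre over $(\tau,[f])$ of codimension at most $n/(4C+2)$ in $\C^n$. Near a point of this fibre, the image of the stratum in $\HH_n\times\PP W$ is a manifold submersing to $\HH_n$. The symmetric matrices $\xi$ such that $(\xi,0)$ is tangent to it form a space of codimension less than $\dim W$. Let $\cQ$ be the annihilator of this space, so that $\dim\cQ<Cn$.

Differentiate the equations $\partial^\alpha\theta_f=0$, $|\alpha|=\mu-2$, along the stratum. The derivatives of order $\mu-1$ vanish, so the heat equation shows that the Hessian of $\partial^\alpha\theta_f$ lies in $\cQ$ along a small connected piece of the fibre. Let $Y\subset B$ be the Zariski closure of this piece, and $c\le n/(4C+2)$ its codimension. For a suitable $\alpha$ the Hessian is a non-zero section $H$ of $\cL\otimes\cQ$ on $Y$. Let $Y_0$ be the open set where $Y$ is smooth and $H$ has maximal rank. Since the derivatives of order $\mu-1$ vanish on $Y$, the image of $H(y)$ is conormal to $Y$. In particular $\rk H\le c$.

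We construct vectors $u_1,u_2,\dots$ and irreducible subvarieties $Y_j\subset Y_0$, for $j\le2C$, with
$$\dim Y_j\ge n-(j+1)c\ge n/2,\qquad H(Y_j)\subset\cQ_j=\{q\in\cQ: qu_1=\dots=qu_j=0\}.$$
Suppose $Y_j$ is given. No constant covector is conormal to $Y$ along a curve, so $\ker H(y)$ is not constant on $Y_j$. Choose $u_{j+1}$ which lies in $\ker H(y)$ for some, but not all, $y\in Y_j$. For the same reason the map $y\mapsto[H(y)u_{j+1}]$ has finite fibres where it is defined. Hence $\dim\cQ_j-\dim\cQ_{j+1}\ge\dim Y_j$. Now $Hu_{j+1}$ is a section of the image bundle of $H$, which has rank at most $c$. Take for $Y_{j+1}$ a component of its zero locus in $Y_j$.

Adding up, $\dim\cQ\ge(2C+1)n/2>Cn$, a contradiction. \eop

We need a version for sums of theta functions of different levels.

\begin{pro}\label{sum}
Let $\tau$ be as in \ref{sing}. Let $\varphi_q:\frac1N\Z^n\to W$ be maps indexed by finitely many positive integers $q$, not all zero, with sum of lengths $M$. Assume that the exponents of each $\varphi_q$ are pairwise incongruent modulo $\Q^n+\tau\Q^n$. Then, for every $\gamma\in\C^n$, the solutions $w$ of
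\begin{equation}\label{rel}
\sum_q q\,\Theta_{\varphi_q}(qw)=0,\qquad \sum_q(\nabla\Theta_{\varphi_q})(qw)\in\C\gamma
\end{equation}
form a set of dimension at most $n-n/(4C+2)+2M$.
\end{pro}

\pf Let $\cV_q$ be the span of the translates of $\varphi_q$. Define a vector bundle $\cE_q$ on $B$ as the quotient of $\C^n\times\cV_q$ by
$$(w+\omega,\varphi)\sim\big(w,\ \e(-q^2(\tfrac12c\cdot\tau c+c\cdot w))\,\varphi(\cdot-qc)\big).$$
It is the product of $\cL^{-q^2}$ with a flat bundle. The flat bundle is a direct sum, over the exponents, of unipotent bundles twisted by elements of $\mathrm{Pic}^0B$. By hypothesis, any two of these elements differ by a non-torsion point.

Regard (\ref{rel}) as a linear condition on an arbitrary element of $\bigoplus\cV_q$. By (\ref{auto}), the identification preserves the first sum, and changes the second by $-2\pi ic$ times the first. So (\ref{rel}) defines subspaces $K_w$ of the fibres of $\cE=\bigoplus\cE_q$.

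Choose a complete flag $0=\cF_0\subset\dots\subset\cF_M=\cE$, coming from translation invariant subspaces, which fills up the $\cE_q$ in decreasing order of $q$. The sets $D_j=\{w\in B: K_w\cap\cF_{j,w}\ne0\}$ are Zariski closed, and it is enough to bound $\dim D_M$. We may assume $\dim D_M\ge M$. Take the largest $j$ for which $D_{j-1}$ is empty or has dimension at most $\dim D_j-2$. Let $Y$ be a component of $D_j$ of maximal dimension. Then $\dim Y>\dim D_M-M$, and a general point of $Y$ lies on a complete irreducible curve in $Y\setminus D_{j-1}$. Let $\Gamma$ be its normalization.

On $\Gamma$ the spaces $K_w\cap\cF_{j,w}$ form a line bundle which maps isomorphically onto $\cF_j/\cF_{j-1}$. This quotient belongs to some index $q$ and some exponent $z$. Consider the resulting map $\cF_j/\cF_{j-1}\to\cF_j$ on $\Gamma$. Its components in $\cE_{q'}$, $q'>q$, vanish for reasons of degree. Its components at the other exponents of $\cE_q$ vanish, because a non-torsion point of $\mathrm{Pic}^0B$ stays non-trivial on $\Gamma$. What remains is a holomorphic section $\sigma$ on $\Gamma$ of a unipotent flat bundle, whose monodromy $U_\omega$ is trivial for $\omega\in N\Z^n$.

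We claim that $\sigma$ is a constant $\Pi$-invariant vector. Suppose this holds modulo one step of an invariant flag, and let $\sigma_0$ be a constant lift. The next coordinate of $\sigma-\sigma_0$ is a holomorphic function on the universal cover of $\Gamma$. Its periods come from the homomorphism $\Pi\to\C$ given by the same coordinate of $(U_\omega-1)\sigma_0$. This class in $H^1(B,\C)$ has type $(1,0)$ on $\Gamma$, hence on $B$. So it is $\C$-linear. It vanishes on $N\Z^n$, so it is zero. The coordinate is then single valued, hence constant, and the claim follows by induction.

Thus $\sigma$ is a map $\e(\nu\cdot z)f$ with $0\ne f\in W$. Along $\Gamma$ we have $\theta_f(z+qw)=0$ and $\nabla\theta_f(z+qw)\in\C\gamma$. The gradient is conormal to the curve, and a non-zero constant covector is not, so the gradient vanishes. As $\Gamma$ varies, $(q,z)$ takes finitely many values and $[f]$ moves in a projective space of dimension less than $M$. By \ref{sing}, $\dim Y\le n-n/(4C+2)+M$. \eop

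\section{Sums of theta functions with a triple zero}

Write $g=s+n$ and $\nu=(\lambda,\mu)\in\Q^s\times\Q^n$. A space $W$ of functions of some level is $s$-{\it split} if there are $\alpha,\gamma\in\Q^s$ such that every $f\in W$ has the form
$$f(\lambda,\mu)=1_{\alpha+\Z^s}(\lambda)\,\e(\gamma\cdot\lambda)f'(\mu).$$
Put
$$Q(\lambda)=\sum_x\lambda_x^2-\frac1{2s}\Big(\sum_x\lambda_x\Big)^2\ \ge\ \tfrac12|\lambda|^2,$$
and fix a real quadratic form $Q'$ in $s$ variables whose coefficients are linearly independent over $\Q$. Let $\tau'\in\HH_n$ and let $b$ be a complex $n\times s$ matrix. A sequence $\tau_j\in\HH_g$ {\it tends to} $(\tau',b)$ if
$$\tau_j=\begin{pmatrix}\sigma_j&{}^tb_j\\ b_j&\tau'_j\end{pmatrix},\qquad \tau'_j\to\tau',\quad b_j\to b,\quad \sigma_j-\frac i\pi(jQ+\sqrt j\,Q')\to0 .$$
Every dense subset of $\HH_g$ contains such a sequence.

\begin{thm}\label{odd}
For every positive integer $R$ there is an $s$ with the following property for all large $g$. Let $W_1,\dots,W_r$, $r\le R$, be $s$-split spaces of dimension at most $Rg$. For almost all $\tau'$, and then almost all $b$, let $\tau_j$ be any sequence tending to $(\tau',b)$. Then the statement below holds at $\tau_j$ for all large $j$.

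Let $F_i=\Theta_{\varphi_i}$, where $\varphi_i(\nu)=\e(\nu\cdot x_i)P_i(\nu)$, $x_i\in\C^g$, and $P_i$ is a $W_i$-valued polynomial of length at most $R$. Suppose that at the origin each $F_i$ vanishes to order at least $2$, and $\sum F_i$ to order at least $3$. Then there are $\beta_i\in\Q^g$, with $\beta_i=0$ whenever $x_i=0$, such that $\sum\e(\beta_i\cdot w)F_i(w)$ is an odd function.
\end{thm}

The proof occupies this section. Put $m=(12R^4+1)(16R^2+2)$. We take $s$ large in terms of $R$, and then $n\ge s$ large. We assume that the columns of $b$ are $\Q$-independent modulo $\Q^n+\tau'\Q^n$.

Suppose there is a counterexample for infinitely many $j$. Fix a non-principal ultrafilter on these $j$, and take all limits along it. We shall show that $b$ lies in a null set which does not depend on the sequence. The index $j$ is mostly suppressed.

\medskip
\noindent{\bf Normalization.} Multiplication of $F_i$ by $\e(\beta\cdot w)$, $\beta\in\Q^g$, does not change its $2$-jet, so the vanishing hypotheses are preserved. Up to a constant factor, it translates $W_i$ and $P_i$ by $\beta$ and replaces $x_i$ by $x_i-\tau\beta$. We may also add a rational vector to $x_i$, if we multiply $W_i$ by a character. Both operations preserve splitness, and vectors in $N\Z^g$ do not change $W_i$. Using such vectors, we arrange that $x_i=(u_i,z_i)$ with $u_i=O(j)$ and $z_i$ bounded.

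Choose a $\Q$-linear complement $E$ of $\Q^n+\tau'\Q^n+b\Q^s$ in $\C^n$. By further operations, independent of $j$, we arrange that $\lim z_i\in E$. No operation is needed when $x_i=0$. Since we started with a counterexample, the even function
$$F(w)=\sum_i\big(F_i(w)+F_i(-w)\big)$$
is not zero. Its $2$-jet at the origin vanishes.

Index the $2r$ summands by $a$. Let $N$ be a common level, and let $W'$ be the span of all the functions $f'$ which occur in the new split spaces and in their reflections. Then $\dim W'\le4R^2n$, and $W'$ belongs to a countable list determined by the original $W_i$. We choose $\tau'$ so that \ref{sing} holds for the whole list, with $C=4R^2$.

In variables $(u,w)\in\C^s\times\C^n$ we have
$$F(u,w)=\sum_\lambda\e(\lambda\cdot u)\,G_\lambda(w+b_j\lambda),\qquad G_\lambda=\e(\tfrac12\lambda\cdot\sigma_j\lambda)\,\Theta_{\psi_\lambda},$$
where $\Theta_{\psi_\lambda}$ is formed with $\tau'_j$, and
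$$\psi_\lambda(\mu)=\sum_{a:\ \lambda\in\alpha_a+\Z^s}\e(\lambda\cdot u_a+\mu\cdot z_a)P_a(\lambda,\mu).$$
Here the $P_a$ are $W'$-valued polynomials of length at most $R$, $u_a=O(j)$ and $\lim z_a\in E$. Since $F$ is even, $G_{-\lambda}(w)=G_\lambda(-w)$.

\medskip
\noindent{\bf Dominant terms.} Let $\cV_a$ be the span of the translates of $\e(\lambda\cdot u_a+\mu\cdot z_a)P_a$, and let $\cV$ be the sum of the restrictions of the $\cV_a$ to $\lambda=0$. Then $\cV$ contains all $\psi_\lambda$, is translation invariant, and has dimension at most $2R^2$.

Give $\cV$ the hermitian norm defined by the values on a fixed box in $\frac1N\Z^n$ with $2R^2$ points on each side. In each coordinate direction the elements of $\cV$ satisfy a linear recurrence of order at most $2R^2$, whose roots stay away from $0$ and $\infty$. Hence $|\psi(\mu)|\le e^{O(1+|\mu|)}\|\psi\|$ uniformly in $j$, and $\Theta_\psi(w)$, $\nabla\Theta_\psi(w)$ are bounded by $e^{O(1+|w|^2)}\|\psi\|$.

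Put $\omega_\lambda=|\e(\frac12\lambda\cdot\sigma_j\lambda)|\,\|\psi_\lambda\|$. For a non-zero linear form $\ell$ on $\Q^s$, put
$$M_\ell=\max_{\ell(\lambda)\ne0}\omega_\lambda,\qquad S(\ell)=\{\lambda:\ \ell(\lambda)\ne0,\ \lim\omega_\lambda/M_\ell>0\}.$$
On each coset of $\Z^s$ the map $\lambda\mapsto\psi_\lambda$ satisfies linear recurrences with roots $e^{O(j)}$. So $\|\psi_\lambda\|$ is at most $e^{O(j(1+|\lambda|))}$ times its maximum over fixed boxes, which we may choose off the hyperplane $\ell=0$. Therefore $M_\ell>0$, and
\begin{equation}\label{tail}
\omega_\lambda\le e^{-j|\lambda|^2/4}M_\ell\quad\mbox{outside a finite set independent of }j.
\end{equation}
In particular $S(\ell)$ is finite and non-empty.

\begin{lemma}\label{sparse}
a) The cardinality of $S(\ell)$ is bounded in terms of $s$ and $R$.

b) There are at least $s/(6R+3)-1$ non-zero rational linear forms $\ell_\beta$ such that every element of every $S(\ell)$ is killed by all but $O(s^{1-1/(2R)})$ of them. The implied constant depends only on $R$.
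\end{lemma}

\pf Define $\xi_a\in\mathbb R^s$ by $|\e(\lambda\cdot u_a)|=\exp(2j\,\xi_a\cdot\lambda+o(j))$. Fix $\lambda\in S(\ell)$ and put $\eta_a=\nabla Q(\lambda)-2\xi_a$. List the indices $a$ with $\lambda\in\alpha_a+\Z^s$, each repeated $R+1$ times, as $a_1,a_2,\dots$. The list has at most $J=2R(R+1)$ entries.

Let $v_1,v_2,\dots\in\Z^s$ be arbitrary, and let $T_v$ be translation by $v$. As $\deg(\ell P_a)\le R$, the operator $\prod_i(1-\e(-v_i\cdot u_{a_i})T_{v_i})$ kills the map $\lambda'\mapsto\ell(\lambda')\psi_{\lambda'}$ on $\lambda+\Z^s$. This expresses $\ell(\lambda)\psi_\lambda$ through the values at the points $\lambda+\sum_{i\in I}v_i$, $I\ne\emptyset$. Since $\omega_\lambda$ is comparable to $M_\ell$, there is a non-empty $I$ with
\begin{equation}\label{move}
\sum_{i\in I}\eta_{a_i}\cdot v_i+Q\Big(\sum_{i\in I}v_i\Big)\ge0 .
\end{equation}

If each $\eta_{a_i}$ had a coordinate of absolute value greater than $J$, then signed unit vectors $v_i$ would violate (\ref{move}) for every $I$. So some $\eta_a$ is bounded by $J$ in all coordinates. This proves a).

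Choose $o_a\in\alpha_a+\Z^s$ with $\xi_a-o_a\in[0,1)^s$, and put $\epsilon=1/\lfloor(s/3)^{1/(2R)}\rfloor$. By the pigeonhole principle there are at least $s/3$ disjoint pairs of coordinates $\{x,y\}$ such that $|(\xi_a-o_a)_x-(\xi_a-o_a)_y|\le\epsilon$ for all $a$. Call such a pair $a$-separated if $(\lambda-o_a)_x\ne(\lambda-o_a)_y$. Suppose $a$ is on our list and $(\lambda-o_a)_x>(\lambda-o_a)_y$. The difference is then at least $1$, so
\begin{equation}\label{pair}
((\eta_a)_y+1)+(-(\eta_a)_x+1)\le2\epsilon .
\end{equation}

Let $d$ be the least integer greater than $2^{J+1}\epsilon s$. Suppose that each $a$ on the list has at least $2^Jd$ separated pairs. Assign to the entry $a_i$ a set of $2^{i-1}d$ of its separated pairs, all these sets being disjoint. By (\ref{pair}), either the sum of the unit vectors at the $y$'s of this set, or minus the sum of those at the $x$'s, is a vector $v_i$ with $\eta_{a_i}\cdot v_i+|v_i|^2\le2^{i-1}d\epsilon$. A non-empty signed sum of the numbers $2^{i-1}d$ has absolute value at least $d$. So for every $I$ the left side of (\ref{move}) is at most $2^Jd\epsilon-d^2/(2s)<0$, a contradiction.

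Hence some $a$ has fewer than $2^Jd=O(s^{1-1/(2R)})$ separated pairs. Divide the pairs into blocks of $2R+1$. For each block $\beta$, take a non-zero rational combination $\ell_\beta$ of its forms $\lambda_x-\lambda_y$ which vanishes on all the $o_a$. Then $\ell_\beta(\lambda)=\ell_\beta(\lambda-o_a)=0$, unless the block contains an $a$-separated pair. \eop

\begin{lemma}\label{chain}
If $s$ is large in terms of $R$, there are forms $\ell_1,\dots,\ell_m$ such that no $S(\ell_i)$ lies in the linear span of $S(\ell_1)\cup\dots\cup S(\ell_{i-1})$.
\end{lemma}

\pf We first bound the number of ties. Let $\Lambda\subset\Q^s$ be a subspace. Let $\Xi$ be the $\Q$-span of the tensors $\lambda\otimes\lambda-\lambda'\otimes\lambda'$, where $\lambda,\lambda'\in\Lambda$ lie in a common $S(\ell)$. We claim
\begin{equation}\label{ties}
\dim\Xi\le2R^3\dim\Lambda+4R^4 .
\end{equation}
Sequences of complex numbers modulo the ultrafilter form a field, and the bounded ones form a valuation ring. Take the matrices by which a basis of $\Lambda\cap\frac1N\Z^s$ acts on the $\cV_a$, in bases containing the defining functions. Take also the matrices of the restriction maps $\cV_a\to\cV$, using an orthonormal basis of $\cV$. Their entries generate a field over $\C$ of transcendence degree at most the right side of (\ref{ties}). By Abhyankar's inequality, the rational rank of its value group has the same bound.

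This field contains the coordinates of $\psi_\lambda$ for all $\lambda\in\Lambda$. So, for a tie between $\lambda$ and $\lambda'$, the value of $\e(\frac12\lambda\cdot\sigma_j\lambda-\frac12\lambda'\cdot\sigma_j\lambda')$ lies in its value group. Finally, $jQ(\xi)+\sqrt j\,Q'(\xi)$ is unbounded for each non-zero rational symmetric tensor $\xi$. Thus independent tensors have independent values, and (\ref{ties}) follows.

Now choose $\rho$ such that the span of $S(\ell_\beta)$ has dimension in $[\rho,2\rho)$ for at least a constant times $s/\log s$ indices $\beta$. Keep only these indices, and let $\Lambda$ be the span of all their $S(\ell_\beta)$. If the lemma is false, then $\dim\Lambda<2m\rho$.

Select $\rho$ independent vectors in each $S(\ell_\beta)$. Put $m'=16R^3(m+R)+1$, and draw $m'$ indices independently at random. Say that a vector selected for one draw survives if it is killed by the forms of all the other draws. By \ref{sparse}, it fails to survive with probability $O(s^{-1/(2R)}\log s)$. So for large $s$ there is an outcome in which each draw has at least $\rho/2$ survivors.

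One survivor from each draw gives $m'$ independent vectors. Hence $m'<2m\rho$, and so $\rho>4$. The squares $\lambda\otimes\lambda$ of all the survivors are independent, as one sees by contracting a relation with each of the drawn forms. Therefore
$$\dim\Xi\ge m'(\rho/2-1)\ge m'\rho/4>4R^3(m+R)\rho,$$
which contradicts (\ref{ties}). \eop

\noindent{\bf End of the proof of \ref{odd}.} Put $S_i=S(\ell_i)$. Choose a linear form $\kappa_i$, integral on $\frac1N\Z^s$, which vanishes on $S_1,\dots,S_{i-1}$ and is positive somewhere on $S_i$. The $\kappa_i$ are independent. For $\lambda\in S_i$ let
$$\psi_{i\lambda}=\lim\ \e(\tfrac12\lambda\cdot\sigma_j\lambda)\,\psi_\lambda/M_{\ell_i}.$$
These maps are non-zero. Their exponents are among the $\lim z_a\in E$, and all their translates together span a space of dimension at most $2R^2$. Let $\Theta_{i\lambda}$ be the corresponding series for $\tau'$.

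The vanishing of the second derivatives of $F$ gives
$$\sum_\lambda\ell_i(\lambda)\kappa_i(\lambda)G_\lambda(b_j\lambda)=0,\qquad\sum_\lambda\ell_i(\lambda)\nabla G_\lambda(b_j\lambda)=0.$$
In both sums the terms for $\lambda$ and $-\lambda$ agree. Divide by $M_{\ell_i}$ and pass to the limit, using (\ref{tail}). With all sums taken over $\lambda\in S_i$, we get
\begin{equation}\label{limit}
\begin{gathered}
\sum_{\kappa_i(\lambda)>0}\ell_i(\lambda)\kappa_i(\lambda)\,\Theta_{i\lambda}(b\lambda)=0,\\
2\sum_{\kappa_i(\lambda)>0}\ell_i(\lambda)\nabla\Theta_{i\lambda}(b\lambda)+\sum_{\kappa_i(\lambda)=0}\ell_i(\lambda)\nabla\Theta_{i\lambda}(b\lambda)=0 .
\end{gathered}
\end{equation}

In what follows $O(1)$ depends only on $s$ and $R$. We can write $\psi_{i\lambda}(\mu)=\pi(T^{N\mu}v_{i\lambda})$, where $T$ is an $n$-tuple of commuting invertible matrices of size $2R^2$, the $v_{i\lambda}$ are vectors, and $\pi:\C^{2R^2}\to W'$ is linear. By \ref{sparse} a), such data form a variety $\mathcal D$ of dimension at most $12R^4n+O(1)$. The equations (\ref{limit}), for $i=1,\dots,m$, define an analytic set $X\subset\mathcal D\times\C^{ns}$. We estimate its dimension at our point.

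Keep the point of $\mathcal D$ fixed, and replace $b\lambda$ by $b\lambda+\sum_i\kappa_i(\lambda)w_i$ with $w_i\in\C^n$. The $i$-th equations involve only $w_1,\dots,w_i$. When $w_1=\dots=w_{i-1}=0$, they imply (\ref{rel}) for $w=w_i$ and
$$\varphi_q(\mu)=\sum_{\lambda\in S_i,\ \kappa_i(\lambda)=q}\ell_i(\lambda)\,\e(\mu\cdot b\lambda)\,\psi_{i\lambda}(\mu).$$
The term for $\lambda$ has its exponents in $E+b\lambda$. Hence different terms cannot cancel, and distinct exponents are incongruent modulo $\Q^n+\tau'\Q^n$. By \ref{sum}, the $i$-th equations therefore impose at least $n/(16R^2+2)-O(1)$ conditions on $w_i$. Apply the fibre dimension inequality to $w_1,\dots,w_m$ in turn. We find that the local dimension of $X$ is at most
$$12R^4n+ns-\frac{mn}{16R^2+2}+O(1)=ns-n+O(1)<ns .$$

The points where $X$ has local dimension less than $ns$ project to a null set in $\C^{ns}$. The set $X$ depends only on $N,W',S_i,\ell_i,\kappa_i$, for which there are countably many choices. So $b$ lies in a fixed null set. \eop

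\section{Very ampleness of $L$}

Put $\Delta=\mathrm{diag}(d_1,\dots,d_g)$ and $A_\tau=\C^g/(\Z^g+\tau\Delta\Z^g)$. Let $V$ be the space of functions on $\Z^g/\Delta\Z^g$. The $\theta_f$, $f\in V$, are the sections of a line bundle $L$ of type $\delta$. Up to translation, every pair of type $\delta$ arises in this way (see [3]). The group $K(L)$ is the image of $\Delta^{-1}\Z^g+\tau\Z^g$.

Let $G$ be the group of the maps $x\mapsto\pm x+a$, $a\in K(L)$. Call $x$ {\it special} if $2x\in K(L)$. The finitely many special points have stabilizers of order two in $G$, and the other points have trivial stabilizers. For $p=\tau a+c$ with $a,c\in\Q^g$, put $f_p(\nu)=f(\nu-a)\e((\nu-a)\cdot c)$. Then
$$\theta_{f_p}(w)=\e(\tfrac12a\cdot\tau a+a\cdot w)\,\theta_f(p+w).$$

It follows that each $\gamma\in G$ has a unitary operator $U_\gamma$ on $V$, independent of $\tau$ and defined up to a scalar, such that $\theta_f\circ\gamma$ is $\theta_{U_\gamma f}$ times the exponential of an affine function. It has the form $(U_\gamma f)(\nu)=\e(\nu\cdot c)f(\pm\nu+a)$. The trace is zero for a non-trivial translation. The map $\nu\mapsto a-\nu$ has at most $2^t$ fixed points on $\Z^g/\Delta\Z^g$. So
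\begin{equation}\label{trace}
|\tr U_\gamma|\le2^t\quad\mbox{for }\gamma\ne1 .
\end{equation}
An eigenvalue of multiplicity $\mu$ gives $|\tr U_\gamma|\ge2\mu-h$. Hence every eigenspace of such a $U_\gamma$ has codimension at least $h^-$.

For a special point $p$, the involution fixing $p$ is represented by the operator $\iota_p$ with $(\iota_pf)_p(\nu)=f_p(-\nu)$. Explicitly,
$$(\iota_pf)(\nu)=\e(-2(\nu+a)\cdot c)f(-\nu-2a).$$
If $d_1$ is odd and $e_1$ is the first unit vector, then
\begin{equation}\label{p0}
\iota_{p_0}=-\iota_0\quad\mbox{for }p_0=(d_1\tau e_1+e_1)/2 .
\end{equation}

\noindent{\bf Relations.} The length $l(P)$ of a polynomial $P$ is also the dimension of the span of $P$ and all its derivatives. The bundle $L$ fails to be $(r-1)$-very ample exactly when there is a {\it relation}
$$\sum_i(P_i(\partial)\theta_f)(x_i)=0\quad\mbox{for all }f\in V,$$
with distinct points $x_i$ of $A$, non-zero $P_i$, and $\sum l(P_i)\le r$.

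Group the $x_i$ into $G$-orbits $c$, and move each $x_i$ to a chosen point of its orbit. This replaces $f$ by $U_if$, where $U_i$ is one of the $U_\gamma$. It changes $P_i$ by a scalar, a translation and possibly a reflection, so lengths are preserved. The left side of the relation becomes $\sum_cF_{c,f}(0)$, with the following notation. For a non-special orbit with chosen point $y_c$,
$$F_{c,f}(w)=\sum_{i\in c}(P_i(\partial)\theta_{U_if})(y_c+w),\qquad M_c=\sum_{i\in c}P_i\otimes U_i .$$
For a special orbit with chosen point $p$, let $F_{c,f}$ be the even part of $\sum_{i\in c}P_i(\partial)\theta_{(U_if)_p}$, and put
$$M_c=\sum_{i\in c}\big(P_i\otimes U_i+P_i^-\otimes\iota_pU_i\big),\qquad P^-(\partial)=P(-\partial).$$
In both cases $M_c$ maps $V$ to $\C[\partial]\otimes V$. Comparing Fourier coefficients, $F_{c,f}=0$ if and only if $M_cf=0$. Put $M=(M_c)_c$.

A {\it family} $\cP$ is obtained as follows. Fix the $U_i$, and the rational coordinates of the chosen special points. Let each $y_c$ run over $\C^g$. For each $c$, let $(P_i)_{i\in c}$ run over a smooth locally closed set of tuples of non-zero polynomials, stable under scaling, the total length being at most $r$. A polynomial $P$ can be written in at most $l(P)-1$ linear forms, so $\dim\cP\le rg+O(1)$. From now on $O(1)$ depends only on $r$. For each $\tau$ we have the map
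$$\Phi_\tau:\cP\to V^*,\qquad \Phi_\tau(\psi)(f)=\sum_cF_{c,f}(0).$$

\begin{pro}\label{rank}
Fix $r$, let $s$ be given by \ref{odd} for $R=4r^2$, and let $g$ be large. Suppose $d_1=\dots=d_s=1$, and take finitely many families. Then every dense open subset of $\HH_g$ contains a $\tau$ with the following property. Let $\psi$ be a zero of $\Phi_\tau$ in one of the families $\cP$, whose chosen points lie in distinct orbits and whose $y_c$ are non-special. Then $d\Phi_\tau$ has rank at least $\rk M$ at $\psi$.

In particular the relations in $\cP$, up to a scalar, have dimension at most $\dim\cP-1-\rk M$ at $\psi$, and this number is non-negative.
\end{pro}

\pf Let $W\subset V$ be a general subspace of dimension $\min(h,2rg)$. The space $\ker M$ is the common kernel of some linear combinations of at most $2r$ fixed operators, so it depends on $O(1)$ parameters. If $\rho<\min(\dim W,\rk M)$, the condition $\rk(M|_W)\le\rho$ has codimension at least $\dim W-\rho$ in the Grassmannian. Hence, for all members of the families,
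$$\rk(M|_W)\ge\min(\rk M,\ 2rg-O(1)).$$
Since $\rk d\Phi_\tau\le rg+O(1)$, it is enough to prove $\rk d\Phi_\tau\ge\rk(M|_W)$.

Partition the zero set of $\Phi$ in $\HH_g\times\cP$ into countably many manifolds, and apply Sard's theorem to their projections to $\HH_g$. For almost all $\tau$, and at every zero of $\Phi_\tau$, the derivatives of $\Phi$ in $\tau$ then lie in the image of $d\Phi_\tau$. Among such $\tau$ in the given open set, choose a sequence as in \ref{odd}, and let $\tau$ be a late term. The split spaces to be used are the spans of the $U_iW$, $i\in c$, for non-special $c$, and of the $(U_iW)_p$ and $(\iota_pU_iW)_p$ for special $c$.

Let $f\in W$ annihilate the image of $d\Phi_\tau$. We must show that $Mf=0$. Scaling the polynomials of one orbit gives $F_{c,f}(0)=0$. Moving $y_c$, or evenness if $c$ is special, gives $\nabla F_{c,f}(0)=0$. By the heat equation, $\sum_cF_{c,f}$ has zero Hessian at the origin. So by \ref{odd} some sum $\sum_c\e(\beta_c\cdot w)F_{c,f}(w)$ is odd, with $\beta_c=0$ for special $c$.

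Let the periods $\omega=a+\tau a'$ of $A_\tau$ act on functions by $F(w)\mapsto\e(\frac12a'\cdot\tau a'+a'\cdot w)F(w+\omega)$. The function $\e(\beta\cdot w)(P(\partial)\theta_f)(x+w)$ is a generalized eigenvector with character $\e(\beta\cdot\omega-a'\cdot x)$, and its reflection has the inverse character. If $(\beta,x)$ and $(\beta',x')$ give equal, respectively inverse, characters, then $x-x'$, respectively $x+x'$, lies in $K(L)$.

So terms of different orbits cannot cancel, and a non-special term cannot cancel its own reflection. Thus $F_{c,f}=0$ for non-special $c$. For special $c$ the function $F_{c,f}$ is both odd and even, so it is zero as well. \eop

\noindent{\bf Reduction to $d_1=\dots=d_s=1$.} Let $\delta'$ be obtained from $\delta$ by replacing the first $s$ entries by $1$. A generic $(A,L)$ of type $\delta$ is the pull back of a generic $(A',L')$ of type $\delta'$ by an isogeny $\pi$, and $\pi^{-1}K(L')\subset K(L)$.

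If $L'$ is $k$-very ample, then so is $L$. Indeed $\pi_*L$ is a sum of translates of $L'$, and for a finite scheme $Z$ the sheaf $\pi_*(L|_Z)$ is a quotient of the restriction of $\pi_*L$ to the image of $Z$.

Suppose $\delta'\ne\delta$. Then $h'\ge2^{g-s}$, and $h'/2^{t'}$ either equals $h/2^t$ or is at least $2^{g-s}$. If $h/2^t\ge3$, then $h'^-\ge h'/3$. So, for large $g$, the numerical hypotheses of the sufficiency proofs below pass from $\delta$ to $\delta'$.

\medskip
\noindent{\bf Proof of \ref{secant}:} Suppose first $\delta=\delta'$. Take the family with $r$ non-special orbits and constant $P_i$. Here $M$ is injective, so by \ref{rank} the map $\Phi_\tau$ is a submersion at the zeros in question. The assertion is a constructible condition on $(A,L)$ and holds at some point of every dense open set. So it holds generically. If $\delta\ne\delta'$, then $h'\ge r(g+1)$. The scheme is then empty for $A'$, and hence for $A$. \eop

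\noindent{\bf Proof of \ref{main}:} The necessity of a) follows by the argument of [8]. Suppose $L$ is very ample and $h^-\le g$. Let $Z$ be the zero scheme of the odd sections. It is non-empty, of dimension at least $g-h^-$. For $x\in Z$ we have $\phi_L(x)=\phi_L(-x)$, so $2x=0$. Hence $h^-=g$ and $Z$ has length $g!\,h$. A quotient of even sections has zero differential at $x$, so the odd sections give local coordinates there and $Z$ is reduced. Thus $g!\,(2g+1)\le4^g$, which is false for $g\ge5$.

For b), compare [10] and [7], Proposition 3.12. Let $\delta=(1,\dots,1,2,\dots,2,4)$ with $d_1=1$. Translation by $e_g/2$ acts on $V$ by $(-1)^{\nu_g}$. The invariant $f$ are even, so by (\ref{p0}) their theta functions vanish at $p_0$. Hence $L$ does not separate $p_0$ from $p_0+e_g/2$.

Now assume a) and b). The type $(2,\dots,2,4)$ is covered by Ohbuchi's theorem [11]: the square of an ample line bundle without fixed divisor is very ample. In all other cases $h\ge3\cdot2^t$, and we may assume $\delta=\delta'$. Also $h\ge2g+3$. The relations of length at most two fall into finitely many families of the following kinds.

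\begin{center}\small
\begin{tabular}{clcc}
 & support & $\dim\cP-1$ & $\rk M$\\ \hline
1 & a non-special point & $g$ & $h$\\
2 & a tangent vector at a non-special point & $2g$ & $h$\\
3 & two points in distinct orbits, not both special & $\le2g+1$ & $h$\\
4 & two points of a non-special orbit, general ratio & $g+1$ & $h$\\
 & \quad the same, one fixed exceptional ratio & $g$ & $\ge h^-$\\
5 & one special point, or two in distinct orbits & $\le1$ & $\ge h^-$\\
6 & $P=\partial_v+z$ at a special point, $z\ne0$ & $g$ & $h$\\
 & \quad the same, $z=0$ & $g-1$ & $\ge h^-$\\
7 & two points of a special orbit, general ratio & $1$ & $\ge h^-$\\
 & \quad the same, one fixed exceptional ratio & $0$ & $\ge1$
\end{tabular}
\end{center}

In row 4 we have $M=1+zU_\gamma$ up to a scalar, where $z$ is the ratio of the two coefficients. The exceptional ratios come from the eigenvalues of $U_\gamma$. In row 6 we have $M=\partial_v\otimes(1-\iota_p)+z\otimes(1+\iota_p)$.

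In row 7 we have $M=(1+\iota_p)(1+zU_\gamma)$, with $\gamma$ a non-trivial translation. For all but finitely many $z$ its rank is at least $\rk(1+\iota_p)\ge h^-$. If $M=0$, then $-1/z$ is an eigenvalue of $U_\gamma$, so $|z|=1$. Taking the trace of $M$ then gives $h\le2\cdot2^t$, which is excluded.

In every row $\rk M>\dim\cP-1$. By \ref{rank} some $A_\tau$ has no relation of length at most two. Very ampleness is an open condition, and the moduli space is irreducible. \eop

\noindent{\bf Proof of \ref{dhs}:} For $d\ge2g+3$ apply \ref{main}. Let $g<d\le2g+1$. The conjectured dimensions are lower bounds by [5], Theorem 1. For the upper bounds use \ref{rank} and the table, with $h^-=\lfloor(d-1)/2\rfloor$.

By row 2, the ramification at non-special points has dimension at most $2g-d$. The finitely many special points matter only for $d=2g+1$. In that case $h^-=g$, and row 6 excludes them. By rows 3 and 4, the pairs identified by $\phi_L$ have dimension at most $\max(2g+1-d,\ g-h^-)=2g+1-d$. \eop

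\section{Higher order embeddings}

We prove \ref{higher}. Put $r=k+1\ge5$ and $D=(r-2)g-\binom{r-2}2$. This is the dimension of the affine variety of quadratic forms of rank at most $r-2$ in $g$ variables. If $q$ is such a form and $z\in\C$, then $l(q+z)\le r$.

\begin{lemma}\label{quadric}
If $d_1$ is odd and $h^-\le D$, then $L$ is not $k$-very ample.
\end{lemma}

\pf The functional $f\mapsto((q(\partial)+z)\theta_{f_{p_0}})(0)$ kills the $(-1)$-eigenspace of $\iota_{p_0}$. By (\ref{p0}) the other eigenspace has dimension $h^-$. So we need only solve $h^-$ linear equations on the projective variety of the pairs $(q,z)$, which has dimension $D$. \eop

If $h\ge3\cdot2^t$ and $h^-\le D$, then $h\le3D<2^g$, so $d_1=1$. Thus \ref{quadric} gives the necessity in \ref{higher}. For the sufficiency we need a lower bound for $\rk M$. It is a variant of the uncertainty inequality for finite groups (see [9]).

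\begin{lemma}\label{unc}
Let $U_1,\dots,U_n$ represent distinct elements of $G$. Let $P_1,\dots,P_n$ be non-zero polynomials with weights $w_i\ge0$. Then there are a number $\rho\ge\frac1n\dim\langle P_1,\dots,P_n\rangle$ and a basis $\{P_i\}_{i\in I}$ of their span such that
$$\sum_{i\in I}w_i\le\rho\sum_{i=1}^nw_i,\qquad \rk\sum_{i=1}^n P_i\otimes U_i\ge\rho h-n2^t .$$
\end{lemma}

\pf Order the weights increasingly, and let $I$ consist of the $i$ for which $P_i$ is not in the span of its predecessors. Let $n_j$ be the number of elements of $I$ among the last $j$ indices, and put $\rho=\max n_j/j$. Summation by parts gives the first inequality.

Take $j$ attaining the maximum, and let $\pi$ be the orthogonal projection onto the kernel of $\sum P_i\otimes U_i$. Work modulo the first $n-j$ polynomials. This shows that $\sum z_iU_i\pi=0$ for all $z$ in a subspace of $\C^j$ of dimension $n_j$, the sum being over the last $j$ indices.

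The hermitian form $z\mapsto\|\sum z_iU_i\pi\|^2$, with the Hilbert--Schmidt norm, has trace $j\rk\pi$ and rank at most $j-n_j$. It is bounded by $\|\sum z_iU_i\|^2$, so by (\ref{trace}) its eigenvalues are at most $h+n2^t$. Hence $\rk\pi\le(1-\rho)(h+n2^t)$. \eop

Let $v(P)$ be the least number of linear forms in which $P$ can be written. It is the dimension of the span of the first derivatives, so $v(P)\le l(P)-1$.

Call $P$ {\it pure} if it is even or odd. Let $P$ be pure of degree at least two. Its derivatives of odd and of even order have opposite parities, so $v(P)\le l(P)-2$. In case of equality, the derivatives of positive even order span a line. This forces $\deg P\le3$, and in degree three it forces $P=\partial_u^3+\partial_v$, which has length four. So equality with $l(P)\ge5$ occurs only for $P=q+z$.

Consider a relation of length at most $r$. For an orbit $c$, put $r_c=\sum_{i\in c}l(P_i)$. Let $u_c$ be the least number of linear forms in which all the $P_i$, $i\in c$, can be written, increased by one if $c$ is non-special. The relations with given $u_c$ lie in finitely many families of dimension at most $g\sum u_c+O(1)$. Apply \ref{unc} to $M_c$, with weights $l(P_i)$ if $c$ is non-special, and with weights $v(P_i)=v(P_i^-)$ if $c$ is special. Call the resulting number $\rho_c$.

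\begin{lemma}\label{count}
We have $\sum_cu_c/\rho_c\le2r-5$, unless the relation consists of a single operator $q(\partial)+z$ at a special point.
\end{lemma}

\pf If $c$ is non-special, then $u_c\le\sum_{i\in I}l(P_i)\le\rho_cr_c$. If $c$ is special and contains $n$ points of the relation, then
\begin{equation}\label{special}
u_c/\rho_c\le2\sum_{i\in c}v(P_i)\le2(r_c-n).
\end{equation}
Suppose $n=1$. If $P$ is not pure, then $\rho_c=1$ and $u_c/\rho_c<r_c$. If $P$ is pure, then $u_c/\rho_c\le2v(P)$. This is at most $r_c$ when $\deg P\le1$, and at most $2r_c-4$ otherwise.

So in all cases $u_c/\rho_c\le\max(r_c,2r_c-4)$. As $r\ge5$, the lemma follows unless there is only one orbit, which is special with $r_c=r$. In that case, $n=1$ is settled by the remarks on pure polynomials, and $n\ge3$ by (\ref{special}).

Let $n=2$, with $l(P_1)\ge3$. By (\ref{special}) we may assume $v(P_i)=l(P_i)-1$ for both $i$. Then $P_1$ is not pure, even after adding a constant. If $P_1,P_1^-,P_2,P_2^-$ span a space of dimension at least three, then $\rho_c\ge3/4$, and $u_c/\rho_c\le\frac43(r-2)\le2r-5$. Otherwise $P_2\in\langle P_1,P_1^-\rangle$. Then $P_2$ is not constant, so $u_c=v(P_1)\le r-3$. Since $\rho_c\ge1/2$, we get $u_c/\rho_c\le2r-6$. \eop

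\noindent{\bf End of the proof of \ref{higher}.} Let $h^->D$ and $h\ge8r^32^t$. We may assume $\delta=\delta'$. Choose $\tau$ as in \ref{rank}, for the families above and for the smooth strata of the families of operators $q(\partial)+z$ at special points. For the latter, $\dim\cP-1\le D<h^-\le\rk M$, so they contain no relation.

For any other relation, put $\rho=\max\rho_c\ge1/(2r)$. By \ref{count},
$$\dim\cP\le\rho(2r-5)g+O(1).$$
By \ref{unc}, and since $h>2D$,
$$\rk M\ge\rho h-2r\,2^t\ge\rho h\Big(1-\frac1{2r}\Big)\ge\rho\Big(2r-5+\frac2r\Big)g-O(1).$$
For large $g$ this contradicts \ref{rank}. So $L$ is $k$-very ample on $A_\tau$, and hence on the generic pair. \eop

\section{Some remarks}

a) Consider the types of [7], in which $1$ and $4$ both occur $a\ge1$ times. Here $h=2^g$ and $t=g-a$. By \ref{main}, for large $g$ the birational morphism of [7] is an embedding exactly when $a\ge2$.

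\medskip
b) The restriction on $g$ in \ref{main} cannot be dropped. The type $(1,5)$ is very ample although $h^-=g$. In the other direction, $(1,3,3)$ satisfies both a) and b), but is never very ample.

To see this, take a generic principally polarized threefold $(B,\Theta)$, a point $a$ of order three, and the quotient $\pi:B\to A=B/\langle a\rangle$. Put $\cE=\pi_*\mathcal O(\Theta)$ and $L=\det\cE$. Then $\pi^*L\equiv3\Theta$ and $K(L)\simeq a^\perp/\langle a\rangle\simeq(\Z/3\Z)^4$, so $L$ has type $(1,3,3)$.

The scheme $\Theta\cap\Theta_a\cap\Theta_{2a}$ is finite, since a generic polarization of type $(1,1,3)$ has finite base locus ([5], Remarks 3). Its quotient by $\langle a\rangle$ is the zero scheme $Z$ of the section of $\cE$, and has length two. The bundles $\cE$ and $\Lambda^2\cE$ have no higher cohomology, because they pull back to sums of ample line bundles. The Koszul complex
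$$0\to\mathcal O_A\to\cE\to\Lambda^2\cE\to I_Z\otimes L\to0$$
therefore gives $H^1(I_Z\otimes L)\simeq H^3(\mathcal O_A)\ne0$. So the generic pair of this type is not very ample, and by openness no pair is. It would be interesting to know the complete list of exceptions.

\end{document}
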